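\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\wt}{\operatorname{wt}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dhm}{\operatorname{DH}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\step}[2]{\medskip\noindent\textit{\underline{Step #1:} #2}\par\smallskip}

\newtheorem{utheorem}{Theorem}
\renewcommand{\theutheorem}{\Alph{utheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
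\begin{document}

\title[Convexity and Brunn--Minkowski for simple modules]{A convexity theorem and a Brunn--Minkowski inequality\\ for simple modules: weights, $K$-types, and Goldie ranks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a connected reductive group $K$ act on a filtered algebra $A$, with $\gr A$ finite over a finitely generated central subalgebra. For every finitely generated simple $(A,K)$-module with finite multiplicities, we prove that the $K$-types asymptotically fill a convex polyhedral cone, and that their multiplicities asymptotically satisfy the Brunn--Minkowski inequality. For coordinate rings of irreducible varieties, these are the convexity theorem for moment cones and Okounkov's log-concavity theorem. The associated variety of a simple module can be reducible, so those results do not apply.

It follows that the asymptotic $K$-support of every irreducible admissible representation of a connected semisimple Lie group with finite center is convex. For simple highest weight modules in every finite type, the asymptotic weight multiplicity is log-concave jointly in the highest weight and the weight. We also obtain two exact inequalities: characters of simple modules, and Goldie ranks of primitive quotients, are log-concave in the highest weight within each regular integral translation family. The proof modifies good filtrations by Langton's procedure.
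\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All algebras and varieties below are over $\C$. We write $\fg$ for a semisimple Lie algebra, with Cartan subalgebra $\fh$, roots $\Delta \supseteq \Delta^+$, simple roots $\{\alpha_i : i \in I\}$, and Weyl group $W$. The half-sums of positive roots and coroots are $\rho$ and $\rho^\vee$, and $\bullet$ is the dot action. The weight lattice is $P$, the dominant integral weights form $P^+$, and $\mathcal{C} = \R_{\geq 0}P^+ \subseteq \fh^*_\R$. Verma and simple modules are denoted $M(\lambda)$ and $L(\lambda)$. The letter $K$ denotes a connected reductive algebraic group, with maximal torus $T$ and character lattice $\Gamma$. Finally, $[x]_+ = \max(x,0)$.

The theorems are collected in Section~\ref{S2}, which can be read first.

\subsection{Weights}

The weights of a finite-dimensional simple $\fg$-module are the lattice points of a convex polytope. Khare \cite{Kh} and Dhillon--Khare \cite{DK} found that convexity persists for every simple highest weight module. Put $J = J_\lambda = \{ i \in I : \langle \lambda, \alpha_i^\vee \rangle \in \Z_{\geq 0}\}$. Then
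\begin{equation}\label{Ewts}
\wt L(\lambda) = \wt L_J(\lambda) - \Z_{\geq 0}(\Delta^+ \setminus \Delta_J^+), \qquad \lambda \in \fh^*.
\end{equation}
Here $L_J(\lambda)$ is the finite-dimensional simple module over the Levi subalgebra with roots $\Delta_J$, and its weights have convex hull $\conv(W_J\lambda)$.

Khare and Teja \cite{KT} went on to determine the weights of all highest weight modules, as finite unions of such sets. These unions need not be convex. Their basic example is
\begin{equation}\label{EV00}
V_{00} = M(0,0)/M(-2,-2) \quad \text{over } \mathfrak{sl}_2 \oplus \mathfrak{sl}_2, \qquad \wt V_{00} = -\Z_{\geq 0}\alpha_1 \,\cup\, -\Z_{\geq 0}\alpha_2 .
\end{equation}
The contrast between \eqref{Ewts} and \eqref{EV00} suggests two questions. Does convexity follow from simplicity alone, with no highest weight theory? And is it the shadow of a concavity property of the multiplicities? We show that on a large scale both answers are yes.

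\subsection{Multiplicities}

The model is commutative. The highest weights in the coordinate ring of an irreducible affine $K$-variety form a semigroup, so they span a convex cone \cite{Br}. Okounkov \cite{Ok1} proved that the asymptotic multiplicities of an irreducible projective $K$-variety satisfy a Brunn--Minkowski inequality; see also \cite{Gr,KK,Ok3}. Applied to flag varieties, this covers the finite-dimensional simple $\fg$-modules.

Less is known for infinite-dimensional modules. The Kazhdan--Lusztig formula expresses $\dim L(\lambda)_\mu$ as a signed sum, in which no concavity is visible. In type $A$, exact log-concavity along root directions was proved for Verma modules and finite-dimensional simple modules by Huh, Matherne, M\'esz\'aros and St.~Dizier \cite{HMMS}, and for parabolic Verma modules by Khare, Matherne and St.~Dizier \cite{KMS}. That property fails already for finite-dimensional modules over $\mathfrak{sp}_4$ \cite{HMMS}. Okounkov's asymptotic form is therefore the natural one to seek in all types.

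The same questions arise for real semisimple groups. The $K$-types of an irreducible admissible representation have an asymptotic cone, introduced by Kashiwara and Vergne \cite{KV}. It controls the discrete decomposability of restrictions \cite{Ko1}, and it is known to be a finite union of convex polyhedral cones \cite{Ko2}.

\subsection{Reducible associated varieties}

Passing to an associated graded module preserves multiplicities, so one might hope to quote the commutative theorems. However, the associated variety of a simple module is often reducible. For an irreducible principal series of $SL_2(\R)$ it is a pair of lines. Reducibility occurs for highest weight modules too \cite{Ta}, even in type $A$ \cite{Wi}. Commutative algebra then yields only a union of convex cones and a sum of log-concave functions. The task is to show that simplicity makes these pieces fit together.

We do so by letting the good filtration depend on the weight being examined. It is improved by the elementary modifications of Langton \cite{La}, which were adapted to filtered connections by Simpson \cite{Si2} and to modules over Lie algebroids by Langer \cite{Lg}. Anything the procedure fails to remove from the chosen weight space produces a proper submodule. For a simple module we thus reach a sheaf of controlled slope, whose sections are bounded by the Le Potier--Simpson estimate. This bound says that a suitable root of the multiplicity function lies below its tangent planes. The strategy of deducing concavity from an upper bound on sections goes back to Grothendieck's proof of the Hodge index theorem \cite{Gro}.

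\section{Main results}\label{S2}

\begin{defn}
A \emph{nearly commutative $K$-algebra} is a unital algebra $A$ with a rational action of $K$ by automorphisms, and an exhaustive $K$-stable algebra filtration $0 = F_{-1}A \subseteq F_0A \subseteq \cdots$, such that $\gr A$ is a finite module over a finitely generated, graded, $K$-stable central subalgebra $Z$.

An \emph{$(A,K)$-module} $M$ is an $A$-module with a compatible rational $K$-action. Submodules are understood to be $K$-stable. For $\mu \in \Gamma$, let $\mult_M(\mu)$ be the multiplicity in $M$ of the simple $K$-module of highest weight $\mu$, and $0$ if $\mu$ is not dominant. Call $M$ \emph{admissible} if it is finitely generated over $A$ and every $\mult_M(\mu)$ is finite.
\end{defn}

Examples of such algebras include enveloping algebras of finite-dimensional Lie algebras and superalgebras, rings of differential operators on smooth affine varieties, finite $W$-algebras, and symplectic reflection algebras.

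Let $M \neq 0$ be admissible. Its \emph{asymptotic cone} $C(M) \subseteq \Gamma_\R$ consists of the limits of the sequences $\mu_j/t_j$ with $\mult_M(\mu_j) \neq 0$ and $t_j \to \infty$. By Lemma~\ref{Lmeasure} below, there is a unique integer $d(M) \geq 0$ for which
\begin{equation}\label{EDH}
\dhm_M := \lim_{t \to \infty} t^{-d(M)} \sum_{\mu \in \Gamma} \mult_M(\mu)\, \delta_{\mu/t}
\end{equation}
exists and is nonzero. The limit is taken against continuous functions of compact support, and we call it the \emph{Duistermaat--Heckman measure} of $M$. Put $d(0) = -\infty$.

\begin{defn}
A nonzero admissible module $M$ is \emph{critical} if $d(M/M') < d(M)$ for every nonzero submodule $M'$. In particular, every simple admissible module is critical.
\end{defn}

\begin{utheorem}\label{TA}
Let $A$ be a nearly commutative $K$-algebra, and let $M$ be an admissible $(A,K)$-module that is simple, or more generally critical.
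\begin{enumerate}
\item The set $C(M)$ is a convex rational polyhedral cone. It is at finite Hausdorff distance from $\{\mu : \mult_M(\mu) \neq 0\}$.
\item The measure $\dhm_M$ has support $C(M)$. With respect to Lebesgue measure on the span of $C(M)$, it has a density $\phi$ that is positive and continuous on the relative interior $C(M)^\circ$, and homogeneous of degree $n = d(M) - \dim C(M) \geq 0$.
\item If $n = 0$, then $\phi$ is constant on $C(M)^\circ$. If $n>0$, then
\begin{equation}\label{EBM}
\phi(x+y)^{1/n} \geq \phi(x)^{1/n} + \phi(y)^{1/n} \qquad \text{for all } x,y \in C(M)^\circ .
\end{equation}
\end{enumerate}
\end{utheorem}

\begin{remark}
A finitely generated commutative domain with finite multiplicities is critical over itself, by Lemma~\ref{Lcrit}. This is the classical case. The module \eqref{EV00} shows that criticality cannot be dropped, even for cyclic indecomposable modules. No holonomicity or unitarity is assumed.
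\end{remark}

We next specialize to $A = U\fg$ and let the central character vary as well. Call $\xi \in \fh^*$ \emph{regular dominant} if $\langle \xi + \rho, \alpha^\vee \rangle \notin \Z_{\leq 0}$ for all $\alpha \in \Delta^+$. Suppose a $\fg$-module $V$ has the central character of $M(\xi)$ for such a $\xi$. For $\lambda \in P^+$, its \emph{translate} $V(\lambda)$ is the summand of $L(\lambda) \otimes V$ with the generalized central character of $M(\xi+\lambda)$. Let $G$ be the simply connected group with Lie algebra $\fg$.

\begin{utheorem}\label{TB}\hfill
\begin{enumerate}
\item The conclusions of Theorem~\ref{TA} hold for the $K$-types of every irreducible admissible representation of a connected semisimple Lie group with finite center. Here $K$ is the complexification of a maximal compact subgroup. In particular, the asymptotic $K$-support is convex.
\item Let $K \to G$ be any homomorphism. Let $V$ be an admissible $(U\fg,K)$-module that is simple over $\fg$ and has regular central character. Then the conclusions of Theorem~\ref{TA} hold for the function
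\[
(\lambda,\mu) \longmapsto \mult_{V(\lambda)}(\mu), \qquad (\lambda,\mu) \in P^+ \times \Gamma,
\]
jointly in both variables.
\end{enumerate}
\end{utheorem}

For highest weight modules this becomes a quantitative form of \eqref{Ewts}. Every dot-regular weight equals $w \bullet \xi$, with $\xi$ regular dominant and $w$ in the integral Weyl group $W_{[\xi]}$.

\begin{utheorem}\label{TC}
Let $\fg$ be simple of rank at least $2$, and put $n = |\Delta^+| - |I|$. Fix a regular dominant $\xi$ and $w \in W_{[\xi]}$, and let $J = J_{w \bullet \xi}$. There is a continuous function $v$ on $\mathcal{C} \times \fh^*_\R$, homogeneous of degree $n$, such that
\[
v(\lambda,\mu) = \lim_{k \to \infty} k^{-n} \dim L\big(w \bullet (\xi + k\lambda)\big)_{w \bullet \xi + k\mu} \qquad (\lambda \in P^+,\ \mu \in \lambda + \Z\Delta).
\]
It vanishes outside the convex cone
\begin{equation}\label{Econe}
C = \big\{ (\lambda,\mu) : \lambda \in \mathcal{C},\ \mu \in \conv(W_J w\lambda) - \R_{\geq 0}(\Delta^+ \setminus \Delta^+_J) \big\}
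\end{equation}
and is positive in the interior of $C$. Moreover, $v^{1/n}$ is concave on $C$.
\end{utheorem}

The case $\xi = 0$, $w = 1$ is the known case of finite-dimensional modules. Although Theorem~\ref{TC} is asymptotic, it has exact consequences. For $x \in \fh_\R$ with all $\alpha_i(x) > 0$, let $\ch_x L = \sum_\mu \dim L_\mu \, e^{\mu(x)}$. This series converges for every highest weight module $L$.

\begin{utheorem}\label{TD}
Let $\fg$ be as in Theorem~\ref{TC}. Let $w \in W$, and suppose $\lambda, \lambda \pm \beta \in P^+$.
\begin{enumerate}
\item For every $x \in \fh_\R$ with all $\alpha_i(x) > 0$,
\[
\big(\ch_x L(w \bullet \lambda)\big)^2 \ \geq\ \ch_x L\big(w \bullet (\lambda+\beta)\big) \cdot \ch_x L\big(w \bullet (\lambda-\beta)\big).
\]
\item Let $g_w(\lambda)$ be the Goldie rank of $U\fg/\operatorname{Ann} L(w \bullet \lambda)$. Then
\[
g_w(\lambda)^2 \ \geq\ g_w(\lambda+\beta)\, g_w(\lambda-\beta).
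\]
More strongly, if Joseph's Goldie rank polynomial $p_w$ has degree $m > 0$, then $p_w^{1/m}$ is concave on $\mathcal{C}$.
\end{enumerate}
\end{utheorem}

For $w = 1$ in type $A$, part (1) is the log-concavity of Schur polynomials in the partition, studied in \cite{Ok2}. For $w=1$, part (2) is clear from Weyl's dimension formula. A general $p_w$ has no such factorization.

\subsection{Organization}
Section~\ref{S3} proves Theorem~\ref{TA}. Its main ingredient is Theorem~\ref{Tbound}, a bound on Hilbert functions that is valid in every degree. Section~\ref{S4} proves Theorem~\ref{TB}. Section~\ref{S5} proves Theorems~\ref{TC} and~\ref{TD}, and lists some questions.

\section{Theorem~\ref{TA}: Convexity and the Brunn--Minkowski inequality}\label{S3}

When $K = T$, an action is a $\Gamma$-grading. We call its degrees \emph{weights}, and call filtration degrees \emph{orders}. ``Graded'' refers to weights, and ``bigraded'' to weights and orders. A \emph{good filtration} of $M$ is an exhaustive increasing filtration by $K$-stable subspaces $F_pM$, compatible with that of $A$, such that $F_pM = 0$ for $p \ll 0$ and $\gr M$ is finitely generated over $\gr A$. Every admissible module has one. The rings $\gr A$ and $A$ are noetherian, so subquotients of admissible modules are admissible.

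We use Hilbert's finiteness theorem repeatedly. If a possibly disconnected reductive group acts rationally on a finitely generated commutative algebra, and compatibly on a finite module, then the invariant subalgebra is finitely generated and each isotypic component of the module is finite over it. Taking an isotypic component is exact, so it commutes with $\gr$.

\subsection{Reduction to tori, and the limit measure}

We may replace $K$ by a finite cover. So assume that $K = K' \times T'$, with $K'$ semisimple and simply connected and $T'$ a torus.

\begin{lemma}\label{Ltorus}
There are a nearly commutative $T$-algebra $A^\sharp$ and an exact functor $M \mapsto M^\sharp$, from admissible $(A,K)$-modules to admissible $(A^\sharp,T)$-modules, such that $\dim M^\sharp_\mu = \mult_M(\mu)$ for all $\mu$. Every graded submodule of $M^\sharp$ equals $(M')^\sharp$ for a submodule $M' \subseteq M$.
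\end{lemma}

\begin{proof}
Let $U \subseteq K'$ be a maximal unipotent subgroup. Let $O$ and $D$ be the rings of regular functions and of global differential operators on $K'/U$. We use two known facts:
\begin{itemize}
\item for the order filtration, $\gr D = \C[T^*(K'/U)]$, and this algebra is finitely generated \cite[\S 3.6]{GR};
\item $O$ is a simple $D$-module \cite{LS}.
\end{itemize}
A $D$-endomorphism of $O$ is multiplication by a function killed by all vector fields, so it is a scalar.

Put $A^\sharp = (A \otimes D)^{K'}$ and $M^\sharp = (M \otimes O)^{K'}$. Let $T'$ act on the first factors, and let $T \cap K'$ act on the second factors by right translation. Under right translation, the weight-$\mu$ part of $O$ is the dual of the simple $K'$-module of highest weight $\mu$. Hence $\dim M^\sharp_\mu = \mult_M(\mu)$. Hilbert's theorem shows that $A^\sharp$ is nearly commutative, with central subalgebra $(Z \otimes \gr D)^{K'}$, and that $M^\sharp$ is finitely generated.

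Let $N \subseteq M^\sharp$ be a graded submodule. Since $O$ is simple with scalar endomorphisms, $(A \otimes D)N = M' \otimes O$ for some $A$-submodule $M'$. The left side is $K$-stable, so $M'$ is too. Projecting onto $K'$-invariants gives $(M')^\sharp = A^\sharp N = N$.
\end{proof}

\begin{lemma}\label{Lmeasure}
Let $M \neq 0$ be admissible. The limit \eqref{EDH} exists and is nonzero for a unique integer $d = d(M) \geq 0$. It is supported in $C(M)$, and $\dhm_M(tE) = t^d \dhm_M(E)$ for Borel sets $E$ and $t>0$. The set $C(M)$ is a finite union of rational polyhedral cones of dimension at most $d$. It is at finite Hausdorff distance from $\{\mu : \mult_M(\mu) \neq 0\}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{Ltorus} we may take $K = T$. For a good filtration, $\gr M$ is a finite graded module over a polynomial ring $\C[z_1,\dots,z_s]$, where $z_i$ has some weight $\beta_i$. By the theory of Gr\"obner bases, $\gr M$ has a homogeneous basis of standard monomials. This basis is a finite disjoint union of sets
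\[
\{ z^\alpha u : \alpha \in \Z_{\geq 0}^X \}, \qquad X \subseteq \{1,\dots,s\}.
\]
The weight spaces are finite-dimensional, so for each piece the $\beta_i$ with $i \in X$ satisfy no nontrivial relation with nonnegative coefficients. The linear map $\R_{\geq 0}^X \to \Gamma_\R$ that they define is therefore proper.

Now $C(M)$ is the union of the images of these maps. The integer $d$ is the largest $|X|$ that occurs, and $\dhm_M$ is the sum, over the pieces with $|X| = d$, of the images of Lebesgue measure. All the assertions follow.
\end{proof}

By these lemmas, it suffices to prove Theorem~\ref{TA} for tori. Note also that $d(M/M') < d(M)$ holds if and only if $d(M') = d(M)$ and $\dhm_{M'} = \dhm_M$.

\subsection{A bound for Hilbert functions}

In this subsection $\Gamma = \Z$, and subscripts denote weights. Weights of both signs are allowed, and $A_0$ may be infinite-dimensional. Call $A$ \emph{standard} if $Z$ can be chosen so that $Z_{\geq 0} = \bigoplus_{k \geq 0} Z_k$ is generated by $Z_0$ and $Z_1$.

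Suppose $A$ is standard. Choose bihomogeneous generators $x_0, \dots, x_q$ of the $Z_0$-module $Z_1$, and let $R$ be the polynomial ring on these symbols. Let $E$ be a finite graded $Z$-module with finite-dimensional weight spaces. Then $E_{\geq 0}$ is finite over $Z_{\geq 0}$: apply Hilbert's theorem to $E \otimes \C[u]$, with $u$ of weight $-1$. Each $E_k$ is finite-dimensional and $Z_0$-stable, so $E_{\geq 0}$ is even finite over $R$. Thus $E$ defines a coherent sheaf on $\mathbb{P}^q$, and $\dim E_k$ equals its Hilbert polynomial for $k \gg 0$. In particular, the Hilbert function of an admissible module is eventually polynomial.

\begin{theorem}\label{Tbound}
Let $A$ be standard, and fix integers $a,e \geq 1$. There is a constant $c$, depending only on $A$, $a$ and $e$, with the following property. Let $M$ be an admissible module and $b \in \mathbb{Q}$, and suppose that as $k \to +\infty$,
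\begin{enumerate}
\item[(i)] $\dim M_k = \frac{a}{e!}(k+b)^e + O(k^{e-2})$;
\item[(ii)] $\dim (M/M')_k = o(k^e)$ for every nonzero graded submodule $M'$.
\end{enumerate}
Then
\[
\dim M_k \leq \frac{a}{e!}\,[k+b+c]_+^e \qquad \text{for every } k \in \Z.
\]
\end{theorem}

We recall what is needed about sheaves; see \cite[\S\S 1.3, 1.6]{HL}. For a coherent sheaf $\mathcal{E}$ of dimension at most $e$ on $\mathbb{P}^q$, write
\[
\chi(\mathcal{E}(k)) = a_0(\mathcal{E}) \frac{k^e}{e!} + a_1(\mathcal{E}) \frac{k^{e-1}}{(e-1)!} + \cdots .
\]
Then $a_0 \in \Z_{\geq 0}$ and $a_1 \in \frac12\Z$. If $a_0 = 0$, then $a_1 \geq 0$. Otherwise the \emph{slope} of $\mathcal{E}$ is $a_1/a_0$, and twisting by $\mathcal{O}(k)$ raises it by $k$. The sheaf is \emph{pure} if it has no nonzero subsheaf of dimension less than $e$.

A nonzero pure sheaf has a unique Harder--Narasimhan filtration, whose factors are pure and slope-semistable, with strictly decreasing slopes. The first of these slopes, $\sigma_{\max}(\mathcal{E})$, is the largest slope of a nonzero subsheaf. There is no nonzero map $\mathcal{E} \to \mathcal{E}'$ if every factor of $\mathcal{E}$ has larger slope than every factor of $\mathcal{E}'$.

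Finally we need the \emph{Le Potier--Simpson estimate} \cite[Theorem 3.3.1]{HL}, \cite[\S 1]{Si1}. There is a constant $c_1$, depending only on $a$ and $e$, such that
\begin{equation}\label{ELPS}
h^0(\mathcal{E}) \leq \frac{a_0(\mathcal{E})}{e!}\,[\sigma_{\max}(\mathcal{E}) + c_1]_+^e \qquad \text{for all pure $\mathcal{E}$ with } 0 < a_0(\mathcal{E}) \leq a .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{Tbound}]
After shifting the weights of $M$, it suffices to bound $\dim M_0$. Put $S = \gr A$ and $b' = \lfloor b \rfloor + 1$. For any good filtration of $M$ and any bigraded $S$-subquotient $E$ of $\gr M$, define
\[
\theta(E) = a_1(E) - b' a_0(E) \in \tfrac12 \Z ,
\]
using the sheaf of $E$. This function is additive in short exact sequences and ignores shifts of the order. It satisfies
\begin{equation}\label{Etheta}
\theta(\gr M) = a(b-b') < 0, \qquad \theta(E) \geq 0 \ \text{ whenever } a_0(E) = 0 .
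\end{equation}

\step{1}{Modifying a good filtration.}

Let $F$ be a good filtration. Let $\mathcal{E}$ be the sheaf of $\gr^F M$, and let $\mathcal{T}$ be its largest subsheaf of dimension less than $e$. Every subsheaf $\mathcal{E}'$ satisfies
\[
a_1(\mathcal{E}') \leq a_1(\mathcal{T}) + a_0(\mathcal{E}')\, \sigma_{\max}(\mathcal{E}/\mathcal{T}).
\]
Hence $\theta$ attains a maximum on the bigraded submodules of $\gr^F M$, and this maximum is at least $\theta(0) = 0$. Choose a maximizer $B$ that is maximal under inclusion, and put $Q = \gr^F M/B$. Then
\begin{equation}\label{Enegative}
\theta(E) < 0 \qquad \text{for every nonzero bigraded submodule } E \subseteq Q .
\end{equation}

Let $F'_pM \subseteq F_pM$ be the preimage of the order-$p$ part of $B$. Since $B$ is an $S$-submodule, $F'$ is compatible with the filtration of $A$. The inclusions $F'_{p-1}M \subseteq F_{p-1}M \subseteq F'_pM$ give an exact sequence of $S$-modules
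\begin{equation}\label{Eflip}
0 \longrightarrow Q \longrightarrow \gr^{F'} M \longrightarrow B \longrightarrow 0 .
\end{equation}
Both maps preserve weights. The first raises the order by one, and the second preserves it. In particular, $F'$ is again good.

Iterating gives filtrations $F^j$ and modules $B^j, Q^j$ for $j \geq 0$. By \eqref{Eflip},
\[
\theta(B^{j+1}) = \theta(B^{j+1} \cap Q^j) + \theta(\text{image of $B^{j+1}$ in } B^j) \leq \theta(B^j).
\]
By \eqref{Enegative}, equality forces $B^{j+1} \cap Q^j = 0$. The numbers $\theta(B^j)$ lie in $\frac12\Z_{\geq 0}$, so they are eventually constant. After discarding finitely many terms, we may assume that the induced maps
\begin{equation}\label{Einj}
B^{j+1} \longrightarrow B^j \qquad \text{and} \qquad Q^j \longrightarrow Q^{j+1}
\end{equation}
are injective for all $j \geq 0$.

\step{2}{For large $j$, $\dim M_0 = \dim Q^j_0$.}

Put $F^\infty_pM = \bigcap_j F^j_pM$ and $M' = \bigcup_p F^\infty_pM$. Then $M'$ is a graded $A$-submodule. We claim that
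\begin{equation}\label{Elimit}
\dim M'_k = \lim_{j \to \infty} \dim B^j_k \qquad \text{for all } k \in \Z .
\end{equation}

Fix $k$. Since $\dim B^j_k + \dim Q^j_k = \dim M_k$ is finite, both maps \eqref{Einj} are bijective in weight $k$ for all $j$ beyond some $j_0$. The second map raises orders by one. So for fixed $p$ and large $j$, the space $Q^j_k$ vanishes in orders at most $p$. Its order-$p$ part is $F^j_pM_k/F^{j+1}_pM_k$. Hence $F^\infty_pM_k = F^j_pM_k$ for large $j$. The dimension of this space is that of the part of $B^j_k \cong B^{j_0}_k$ in orders at most $p$. Letting $p \to \infty$ proves \eqref{Elimit}.

Next, $\theta(Q^0) = \theta(\gr M) - \theta(B^0) < 0$, so $a_0(Q^0) > 0$ by \eqref{Etheta}. By \eqref{Elimit}, $\dim (M/M')_k \geq \dim Q^0_k$ for all $k$. Hypothesis (ii) now forces $M' = 0$. Thus $B^j_0 = 0$ for large $j$, as required.

\step{3}{Bounding the slopes of the sheaf of $Q^j$.}

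Fix $j$ as in Step 2. Write $Q = Q^j$, and let $\mathcal{Q}$ be its sheaf. Choose finitely many bihomogeneous algebra generators $s_i$ of $S$, of weights $k_i$, and a constant $c_0 \geq 0$ with all $k_i \leq c_0$. Since $Z$ is central, $s_i$ induces a map of sheaves $\mathcal{Q} \to \mathcal{Q}(k_i)$.

For a subsheaf $\mathcal{E} \subseteq \mathcal{Q}$, let $Q[\mathcal{E}] \subseteq Q$ be the preimage of $\bigoplus_{k \in \Z} H^0(\mathcal{E}(k))$. Its sheaf is $\mathcal{E}$. It is an $S$-submodule as soon as $s_i\mathcal{E} \subseteq \mathcal{E}(k_i)$ for all $i$. The grading by order gives an action of $\C^\times$ on $Q$, which covers a linear action on $\mathbb{P}^q$. If $\mathcal{E}$ is preserved by this action, then $Q[\mathcal{E}]$ is bigraded. The subsheaves used next are canonical, so they are preserved.

First let $\mathcal{E}$ be the largest subsheaf of dimension less than $e$. It is respected by every $s_i$. By \eqref{Etheta} and \eqref{Enegative}, $Q[\mathcal{E}] = 0$. Hence $\mathcal{Q}$ is pure and $Q_0 \to H^0(\mathcal{Q})$ is injective.

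Now let $0 = \mathcal{Q}_0 \subset \cdots \subset \mathcal{Q}_l = \mathcal{Q}$ be the Harder--Narasimhan filtration, with slopes $\sigma_1 > \cdots > \sigma_l$. Here $1 \leq l \leq a_0(Q) \leq a$. Let $u$ be the least index with $\sigma_u - \sigma_{u+1} > c_0$, and let $u = l$ if there is none. Every map $\mathcal{Q}_u \to (\mathcal{Q}/\mathcal{Q}_u)(k_i)$ vanishes, by comparison of slopes. So $Q[\mathcal{Q}_u]$ is a nonzero bigraded $S$-submodule. By \eqref{Enegative}, the slope of $\mathcal{Q}_u$ is less than $b'$. That slope is at least $\sigma_u \geq \sigma_1 - (a-1)c_0$. Therefore
\[
\sigma_{\max}(\mathcal{Q}) = \sigma_1 < b + 1 + (a-1)c_0 .
\]
Since $\dim M_0 = \dim Q_0 \leq h^0(\mathcal{Q})$, the theorem follows from \eqref{ELPS} with $c = 1 + (a-1)c_0 + c_1$.
\end{proof}

\subsection{Proof of Theorem~\ref{TA}}

We use the following theorem of Borell \cite{Bo1,Bo2}. If probability measures on $\R^r$ with log-concave densities converge weakly to a probability measure, then the limit has a log-concave density with respect to Lebesgue measure on the affine hull of its support. We also need an elementary fact.

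\begin{lemma}\label{Lhomog}
Let $\phi > 0$ be log-concave on a relatively open convex cone, and homogeneous of degree $n \geq 0$. If $n > 0$, then $\phi^{1/n}$ is superadditive, and hence concave. If $n = 0$, then $\phi$ is constant.
\end{lemma}

\begin{proof}
For $0 < s < 1$, log-concavity gives $\phi(x+y) \geq \phi\big(\frac{x}{1-s}\big)^{1-s} \phi\big(\frac{y}{s}\big)^s$. If $n > 0$, take $s = \phi(y)^{1/n}/(\phi(x)^{1/n} + \phi(y)^{1/n})$. If $n = 0$, let $s \to 1$ to get $\phi(x+y) \geq \phi(y)$. Given $y$ and $z$ in the cone, $z - \varepsilon y$ lies in it for small $\varepsilon>0$. Hence $\phi(z) \geq \phi(\varepsilon y) = \phi(y)$, and $\phi$ is constant by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TA}]
We may assume that $K = T$ and $\Gamma = \Z^r$, with standard basis $e_1, \dots, e_r$. Put $d = d(M)$.

\step{1}{Smoothing the multiplicities.}

Let $\widetilde\Gamma = \Gamma \oplus \Z$, with basis $\epsilon_0 = (0,1)$ and $\epsilon_i = (e_i,1)$ for $1 \leq i \leq r$. Let $Y$ be a polynomial ring with three variables of each weight $\epsilon_i$, placed in order $0$. Put
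\[
\widetilde A = A \otimes Y, \qquad \widetilde M = M \otimes Y, \qquad h(\nu) = \dim \widetilde M_\nu = \sum_{\mu \in \Gamma} \dim M_\mu \cdot \dim Y_{\nu - \mu} .
\]
Only weights $\mu$ with $|\mu| = O(|\nu|)$ contribute to the sum, so $\widetilde M$ is admissible.

For $\nu = \sum \nu_i \epsilon_i$, the dimension of $Y_\nu$ is $\prod_i \binom{\nu_i+2}{2}$ if all $\nu_i \geq 0$, and $0$ otherwise. Define
\[
\kappa\Big(\sum_i x_i\epsilon_i\Big) = \prod_{i=0}^r \frac{[x_i]_+^2}{2}, \qquad f(x) = \int_{\Gamma_\R} \kappa(x-y) \, d\dhm_M(y), \qquad e = d + 2(r+1).
\]
The integrand is continuous and has compact support, locally uniformly in $x$. So $f$ is continuous on $\widetilde\Gamma_\R$. It is nonzero and homogeneous of degree $e$. We record three properties.
\begin{enumerate}
\item[(a)] If $t \to \infty$ and $\nu_t/t \to x$, then $t^{-e}h(\nu_t) \to f(x)$.
\item[(b)] The same limit holds for the Hilbert function of every nonzero graded submodule $N \subseteq \widetilde M$.
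\item[(c)] Let $\nabla_i h(\nu) = h(\nu) - h(\nu - \epsilon_i)$. Then $\nabla_i\nabla_j h(\nu) = O(|\nu|^{e-2})$ for all $i,j$.
\end{enumerate}

For (a), the difference $t^{-2(r+1)} \dim Y_{\nu_t - \mu} - \kappa(x - \mu/t)$ tends to $0$ uniformly for $|\mu| = O(t)$. The sum of $\dim M_\mu$ over this range is $O(t^d)$. Now apply \eqref{EDH}.

For (b), fix a monomial order on $Y$. For a monomial $u$, let $M^u$ be the set of $m \in M$ such that $N$ contains an element $m \otimes u + (\text{lower terms})$. This is a graded $A$-submodule of $M$. We have $M^u \subseteq M^{uu'}$ for all monomials $u'$, and $N$ has the same Hilbert function as $\bigoplus_u M^u \otimes u$. Choose $u$ with $M^u \neq 0$. Then
\[
\dim (M^u \otimes uY)_\nu \leq \dim N_\nu \leq h(\nu).
\]
By criticality, $d(M^u) = d$ and $\dhm_{M^u} = \dhm_M$. So (b) follows from (a) for $M^u$ and for $M$.

For (c), the function $\nabla_i\nabla_j h$ is the Hilbert function of $M \otimes Y'$, where $Y'$ is obtained from $Y$ by deleting two variables. At least one variable of each weight remains, so $\dim Y'_\nu = O(|\nu|^{2r})$. This gives (c).

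\step{2}{Let $\gamma \in \widetilde\Gamma$ satisfy $f(\gamma) > 0$. There is a linear function $\ell_\gamma$ on $\widetilde\Gamma_\R$ such that}
\begin{equation}\label{Etangent}
f^{1/e} \leq [\ell_\gamma]_+ \ \text{ everywhere}, \qquad \ell_\gamma(\gamma) = f(\gamma)^{1/e}, \qquad \ell_\gamma \geq 0 \ \text{ on } C(M).
\end{equation}

By Hilbert's theorem, the $\Z$-graded algebra $A' = \bigoplus_{k \in \Z} \widetilde A_{k\gamma}$ is nearly commutative. The algebra $\bigoplus_{k \geq 0} (Z \otimes Y)_{k\gamma}$ is finitely generated, so one of its Veronese subalgebras is generated in degrees $0$ and $1$. Replacing $\gamma$ by a positive multiple does not affect \eqref{Etangent}. We may therefore assume that $A'$ is standard.

For $\nu \in \widetilde\Gamma$, the $A'$-module $N^\nu = \bigoplus_{k \in \Z} \widetilde M_{\nu + k\gamma}$ is admissible, again by Hilbert's theorem. By (a), its Hilbert polynomial has leading term $f(\gamma)k^e$. So there is a unique $b(\nu) \in \mathbb{Q}$ with
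\[
h(\nu + k\gamma) = f(\gamma)\,(k + b(\nu))^e + O(k^{e-2}) \qquad (k \to +\infty).
\]
By (c), all second differences of $b$ vanish. Hence $b(\nu) = b(0) + \ell(\nu)$ with $\ell$ linear. Also $b(\nu+\gamma) = b(\nu) + 1$, so $\ell(\gamma) = 1$.

If $N'$ is a nonzero graded $A'$-submodule of $N^\nu$, then $\widetilde A N' \cap N^\nu = N'$. By (b), $\dim (N^\nu/N')_k = o(k^e)$. Thus Theorem~\ref{Tbound} applies to every $N^\nu$, with the same algebra $A'$, the same $e$, and the same $a = e!f(\gamma)$. Taking $k = 0$ there gives a constant $c'$ such that
\[
h(\nu) \leq f(\gamma)\,[\ell(\nu) + c']_+^e \qquad \text{for all } \nu \in \widetilde\Gamma .
\]
Put $\ell_\gamma = f(\gamma)^{1/e}\ell$. The first assertion in \eqref{Etangent} follows from (a), and the second from $\ell(\gamma) = 1$. The third holds because $\ell(\mu) > -c'$ for every weight $\mu$ of $M$.

\step{3}{The open set $\Omega = \{f > 0\}$ is convex, $f^{1/e}$ is concave on it, and $C(M) \subseteq \overline\Omega$.}

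Let $\Psi = \inf_\gamma \ell_\gamma$, the infimum being over $\gamma \in \Omega \cap \widetilde\Gamma$. Let $\Theta = \{\Psi \geq 0\}$, a closed convex cone. By \eqref{Etangent}, $\Psi \geq f^{1/e}$ on $\Omega$, with equality at rational points. Also $\Theta$ contains $\Omega$ and $C(M)$.

On the interior $\Theta^\circ$, the function $\Psi$ is finite, concave, nonnegative, and not identically zero. It is therefore continuous and positive there. By continuity, $\Psi = f^{1/e}$ on $\overline\Omega \cap \Theta^\circ$. Hence $\overline\Omega \cap \Theta^\circ = \Omega$. So $\Omega$ is nonempty, open and closed in the connected set $\Theta^\circ$, and $\Omega = \Theta^\circ$. This proves all three claims.

\step{4}{Removing the smoothing.}

Fix $\tau > 0$. By Step 3, the function $y \mapsto f(y,\tau)$ is log-concave on $\Gamma_\R$. Up to a positive constant, it is the convolution of $\dhm_M$ with a probability density supported within distance $O(\tau)$ of the origin.

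In particular, $f(y,\tau) > 0$ implies that $y$ is within $O(\tau)$ of $\supp \dhm_M$. Hence $\overline\Omega \cap \Gamma_\R \subseteq \supp \dhm_M$. By Step 3 and Lemma~\ref{Lmeasure}, $\supp \dhm_M = C(M)$.

Now fix $\eta > 0$, and multiply these convolutions by $\exp(-\eta|y|^2)$. We obtain finite measures with log-concave densities. Since $\dhm_M$ has polynomial growth, they converge weakly to $\exp(-\eta|y|^2)\dhm_M$ as $\tau \to 0$. Normalize them and apply Borell's theorem. It shows that $C(M)$ is convex, and that $\dhm_M$ has a density $\phi$ on the span of $C(M)$ for which $\exp(-\eta|y|^2)\phi(y)$ is log-concave. This density is positive and continuous on $C(M)^\circ$, so it does not depend on $\eta$ there. Letting $\eta \to 0$ shows that $\phi$ is log-concave.

By Lemma~\ref{Lmeasure}, the convex cone $C(M)$ is generated by finitely many rational vectors and has the stated distance property. The same lemma shows that $\phi$ is homogeneous of degree $d - \dim C(M) \geq 0$. Lemma~\ref{Lhomog} finishes the proof.
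\end{proof}

\section{Theorem~\ref{TB}: $K$-types and translation families}\label{S4}

The sum of a translation family is a module over a larger algebra. It is not simple, but it is critical by the following criterion.

\begin{lemma}\label{Lcrit}
Let $M \neq 0$ be an admissible $(A,K)$-module. Suppose every nonzero submodule $M'$ contains $sM$, for some $K$-highest weight vector $s \in A$ that acts injectively on $M$. Then $M$ is critical.
\end{lemma}

\begin{proof}
Let $\beta$ be the weight of $s$. Multiplication by $s$ sends the highest weight vectors of $M$ injectively to highest weight vectors of $M'$. Hence $\mult_M(\mu - \beta) \leq \mult_{M'}(\mu) \leq \mult_M(\mu)$. It follows that $d(M') = d(M)$ and $\dhm_{M'} = \dhm_M$.
\end{proof}

Let $\mathcal{B}$ be the flag variety of $G$. For $\lambda \in P^+$, let $\mathcal{O}(\lambda)$ be the globally generated line bundle with space of sections $L(\lambda)$. We use Beilinson--Bernstein localization in the following form \cite{BB,BG}. For regular dominant $\xi$, taking global sections is an equivalence from quasi-coherent modules over a sheaf $\mathcal{D}_\xi$ of twisted differential operators to $\fg$-modules with the central character of $M(\xi)$. Tensoring with $\mathcal{O}(\lambda)$ is an equivalence from $\mathcal{D}_\xi$-modules to $\mathcal{D}_{\xi+\lambda}$-modules, and it corresponds to $V \mapsto V(\lambda)$. Note that $\xi + \lambda$ is again regular dominant.

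\begin{proof}[Proof of Theorem~\ref{TB}]
In (1), the maximal compact subgroup is connected, and the $K$-finite vectors form a simple admissible $(U\fg,K)$-module. So Theorem~\ref{TA} applies.

For (2), let $\mathcal{V}$ be the localization of $V$. It is a simple $\mathcal{D}_\xi$-module with a compatible $K$-action. Each $V(\lambda) = H^0(\mathcal{B}, \mathcal{V} \otimes \mathcal{O}(\lambda))$ is a simple $\fg$-module. Put
\[
R = \bigoplus_{\lambda \in P^+} H^0(\mathcal{B}, \mathcal{O}(\lambda)), \qquad A = R \rtimes U\fg, \qquad M = \bigoplus_{\lambda \in P^+} V(\lambda).
\]
Filter $A$ by the PBW filtration, with $R$ in order $0$. Then $\gr A = R \otimes \operatorname{Sym}\fg$ is commutative and finitely generated. Let $H$ be the torus with character lattice $P$, acting through the gradings by $\lambda$. Then $M$ is an $(A, H \times K)$-module, and its multiplicity function is the one in the theorem. It remains to prove that $M$ is admissible and critical.

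Let $s \in R_\lambda$. The local sections of $\mathcal{V}$ killed by a power of $s$ form a $\mathcal{D}_\xi$-submodule. So $s$ acts either injectively or locally nilpotently on $\mathcal{V}$. The elements of the second kind form a $K$-stable subspace of $R_\lambda$. This subspace is proper, since $\mathcal{O}(\lambda)$ is globally generated and $\mathcal{V} \neq 0$. Choose a $K$-highest weight vector $s_\lambda$ in a $K$-stable complement. It acts injectively on $\mathcal{V}$, hence on $M$.

Consequently $R_{\lambda'}V(\lambda)$ is a nonzero $\fg$-submodule of $V(\lambda+\lambda')$. By simplicity,
\begin{equation}\label{Egenerate}
R_{\lambda'}V(\lambda) = V(\lambda+\lambda') \qquad (\lambda,\lambda' \in P^+).
\end{equation}
Thus $M$ is generated by the cyclic $\fg$-module $V$. Each $V(\lambda)$ is a summand of $L(\lambda) \otimes V$, so it has finite $K$-multiplicities. Hence $M$ is admissible.

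A nonzero submodule of $M$ is $H$-stable, so it contains some $V(\lambda)$. By \eqref{Egenerate} it contains every $V(\lambda+\lambda')$, and therefore contains $s_\lambda M$. By Lemma~\ref{Lcrit}, $M$ is critical.
\end{proof}

\section{Theorems~\ref{TC} and~\ref{TD}: Weight multiplicities, characters, and Goldie ranks}\label{S5}

Fix $\fg$, $n$, $\xi$ and $w$ as in Theorem~\ref{TC}. By the translation principle \cite[Chapter 7]{Hu}, the translates of $L(w \bullet \xi)$ are the modules $L(w \bullet (\xi+\lambda))$, and
\begin{equation}\label{EKL}
\ch L(w \bullet (\xi+\lambda)) = \sum_{y \in W_{[\xi]}} c_y \ch M(y \bullet (\xi+\lambda)) \qquad (\lambda \in P^+),
\end{equation}
with integers $c_y$ independent of $\lambda$, and $c_w = 1$. We do not need the values of the other $c_y$.

\subsection{Weight multiplicities}

For $\beta \in \fh_\R^*$, consider the tuples $(t_\alpha) \in \R_{\geq 0}^n$, indexed by the non-simple positive roots, for which $\beta - \sum t_\alpha\alpha$ has nonnegative coordinates in the simple roots. They form a polytope; let $\vol(\beta)$ be its volume. Every simple root occurs in some non-simple root, so each defining inequality has nonzero linear part. Hence $\vol$ is continuous. It is homogeneous of degree $n$, and it is the density of the image of Lebesgue measure under $\R_{\geq 0}^{\Delta^+} \to \fh_\R^*$.

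For $\beta \in \Z\Delta$, the Kostant partition function $\mathcal{K}(\beta)$ counts the lattice points of this polytope. Therefore
\begin{equation}\label{EKostant}
\mathcal{K}(\beta) = \vol(\beta) + O(1 + |\beta|^{n-1}).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{TC}]
Define $v(\lambda,\mu) = \sum_y c_y \vol(y\lambda - \mu)$. By \eqref{EKL} and \eqref{EKostant},
\begin{equation}\label{Easymp}
\dim L(w \bullet (\xi+\lambda))_{w \bullet \xi + \mu} = v(\lambda,\mu) + o\big((|\lambda| + |\mu|)^n\big)
\end{equation}
uniformly for $\lambda \in P^+$ and $\mu \in \lambda + \Z\Delta$. The left side vanishes for other $\mu$. This gives the stated limit.

The function $v$ is not identically zero. Indeed, if $c_y \neq 0$, then $y \bullet (\xi+\lambda) \leq w \bullet (\xi+\lambda)$ for all $\lambda \in P^+$. Hence $w\lambda - y\lambda \in \R_{\geq 0}\Delta^+$ for all $\lambda \in \mathcal{C}$. For regular $\lambda$ and small $\varepsilon > 0$, only $y = w$ contributes at $\mu = w\lambda - \varepsilon\rho$, and $v(\lambda,\mu) = \vol(\varepsilon\rho) > 0$.

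Let $K$ be the maximal torus of $G$. Let it act on $V = L(w \bullet \xi)$ through the weights shifted by $-w \bullet \xi$. By \eqref{Easymp}, the Duistermaat--Heckman measure of $M = \bigoplus_\lambda V(\lambda)$ is a positive multiple of $v \, d\lambda\, d\mu$. Apply Theorem~\ref{TB}(2), and use the continuity of $v$. We find that $v$ vanishes off the convex cone $C(M)$, that it is positive in the interior, and that $v^{1/n}$ is concave on $C(M)$.

It remains to identify $C(M)$. For $\lambda \in P^+$,
\[
J_{w \bullet (\xi+\lambda)} = \{ i \in I : \langle \xi + \lambda + \rho, w^{-1}\alpha_i^\vee \rangle \in \Z_{>0} \} = J,
\]
because $\xi$ is regular dominant. So \eqref{Ewts} shows that $C(M)$ lies in the closed set $C$ of \eqref{Econe}. It also shows that $C(M)$ contains $(\lambda, uw\lambda)$ for $\lambda \in \mathcal{C}$ and $u \in W_J$, and contains $(0,-\alpha)$ for $\alpha \in \Delta^+ \setminus \Delta_J^+$. By convexity, $C(M) = C$.
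\end{proof}

\subsection{Exact inequalities}

Now take $\xi = 0$, so that $W_{[\xi]} = W$. With $c_y$ as in \eqref{EKL}, put
\[
q_j(\lambda) = \sum_{y \in W} c_y \langle y\lambda, \rho^\vee \rangle^j ,
\]
and let $m$ be the least $j \geq 0$ for which the polynomial $q_j$ is nonzero. We use Joseph's theorem \cite{Jo}; see also \cite[Kapitel 12 and 14]{Ja}. It states that $g_w(\lambda) = p_w(\lambda+\rho)$ for all $\lambda \in P^+$, where the Goldie rank polynomial $p_w$ is a nonzero scalar multiple of $q_m$.

\begin{proof}[Proof of Theorem~\ref{TD}]
Let $x \in \fh_\R$ have all $\alpha_i(x) > 0$, and put $\Phi(\lambda,x) = \sum_y c_y \, e^{(y\lambda)(x)}$. Normalize Lebesgue measure on $\fh^*_\R$ by the root lattice. Then $\int \vol(\beta)e^{-\beta(x)}d\beta = \prod_{\alpha \in \Delta^+} \alpha(x)^{-1}$, and so
\[
\Phi(\lambda,x) = \prod_{\alpha \in \Delta^+} \alpha(x) \cdot \int_{\fh^*_\R} v(\lambda,\mu)\, e^{\mu(x)} \, d\mu \qquad (\lambda \in \mathcal{C}).
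\]
By Theorem~\ref{TC}, the integrand is log-concave in $(\lambda,\mu)$. Pr\'ekopa's theorem \cite{Pr} says that integrating out some variables preserves log-concavity. Hence $\Phi(\cdot,x)$ is nonnegative and log-concave on $\mathcal{C}$. By \eqref{EKL},
\[
\ch_x L(w \bullet \lambda) = \frac{\Phi(\lambda+\rho,x)}{\prod_{\alpha \in \Delta^+} (e^{\alpha(x)/2} - e^{-\alpha(x)/2})} .
\]
The denominator is positive and independent of $\lambda$. This proves (1).

For (2), observe that
\[
q_m(\lambda) = \lim_{\tau \to 0^+} m!\, \tau^{-m}\, \Phi(\lambda, \tau\rho^\vee).
\]
So $q_m$ is nonnegative and log-concave on $\mathcal{C}$. The subset of $\mathcal{C}$ on which it is positive is convex and dense, and hence contains the interior. Goldie ranks are positive, so $p_w$ is a positive multiple of $q_m$. This gives the inequality for $g_w$. If $m > 0$, then Lemma~\ref{Lhomog} and continuity give the concavity of $p_w^{1/m}$.
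\end{proof}

\subsection{Concluding remarks and questions}

Theorem~\ref{TA} shows that the large-scale convexity in \eqref{Ewts} is a general property of simple modules. The proof never identifies the components of the associated variety or their multiplicities. We close with three questions that it leaves open.
\begin{enumerate}
\item For highest weight modules, the cone of a translation family is given explicitly by \eqref{Econe}. What is the corresponding convex cone for an irreducible Harish-Chandra module, in terms of its Langlands parameter?
\item When does equality hold in \eqref{EBM}, or in Theorem~\ref{TD}(2)?
\item The weight formulas of \cite{DK,KT} hold over all Kac--Moody algebras. Our argument needs $\gr A$ to be finitely generated, so it does not reach infinite type. Does Theorem~\ref{TD}(1) hold there, wherever the characters converge?
\end{enumerate}

\end{document}
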